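\documentclass[11pt]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\operatorname{SL}}

\title{Explicit Edge Expanders Beyond the Spectral Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $d\geq3$, we give a strongly explicit family of $d$-regular graphs in which every set $S$ of up to a small constant fraction of the vertices has $(d-O(d^{1/3}))|S|$ outgoing edges. The best previous guarantee, $(d-O(\sqrt d))|S|$, came from Ramanujan graphs, and Hsieh, Lubotzky, Mohanty, Reiner, and Zhang (2025) asked whether it could be beaten. Our graphs can be made twosided lossless vertex expanders at the same time. The construction also yields explicit sparse matrices with the $\ell_p$-restricted isometry property at linear sparsity for every $p<2$, which was known only for $p<3/2$.

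These results follow from one statement about graph lifts. Given a bipartite graph covered by pieces, no two of which share a cycle, we construct lifts in which every small subgraph is a forest over each piece, once each vertex is removed from a single piece. We also show that the exponent $1/3$ is optimal, in a precise sense, for arguments that combine local structure with spectral bounds.
\end{abstract}

\section{Introduction}
\label{sec:intro}

We construct constant-degree graphs whose small sets have better edge expansion than a bound on the second eigenvalue can guarantee. In a regular graph, a set has many outgoing edges exactly when it induces a sparse subgraph, so we work with the following definition.

\begin{definition}
A graph $G$ is \textbf{$(\mu,\alpha)$-sparse} if every nonempty $S\subseteq V(G)$ with $|S|\leq\mu|V(G)|$ induces a subgraph of average degree at most $\alpha$. If $G$ is $d$-regular, this says that at least $(d-\alpha)|S|$ edges leave $S$.
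\end{definition}

A random $d$-regular graph is $(\mu,2+\epsilon)$-sparse with high probability, for a constant $\mu=\mu(d,\epsilon)>0$ (see \cite{HLW06}). Explicit graphs have been far from this value. Kahale~\cite{Kah95} proved that Ramanujan graphs achieve $\alpha=\sqrt{d-1}+1+\epsilon$, and Kamber and Kaufman~\cite{KK22} found Ramanujan graphs for which his bound is tight. Kunisky and Yu~\cite{KY24} gave evidence that no efficient algorithm certifies a better bound even for random graphs.

The corresponding spectral barrier for \emph{vertex} expansion has been overcome. Call a biregular bipartite graph a \textbf{twosided $(\mu,\epsilon)$-lossless expander} if every set $S$ that lies in one side, and contains at most a $\mu$ fraction of that side, has at least $1-\epsilon$ times as many neighbors as incident edges. Graphs with this property on one side were built by Capalbo, Reingold, Vadhan, and Wigderson~\cite{CRVW02}, and more simply by Golowich~\cite{Gol24} and by Cohen, Roth, and Ta-Shma~\cite{CRT23}. After progress in \cite{HMMP24,HLMOZ25}, Hsieh, Lubotzky, Mohanty, Reiner, and Zhang~\cite{HLMRZ25} obtained it on both sides (see also \cite{AIRT26}). For fixed $\epsilon$, however, their graphs contain constant-sized subgraphs of degree $\Omega(d)$. They asked whether one can construct edge expanders beyond the spectral guarantee. To our knowledge, no explicit family with $\alpha=o(\sqrt d)$ was known. Our main result answers their question.

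\begin{theorem}
\label{thm:main}
Let $d\geq3$, and let $q$ be the least prime with $q^3\geq d$. For some $\mu=\mu(d)>0$, there is a strongly explicit infinite family of simple $d$-regular bipartite graphs that are $(\mu,\alpha)$-sparse with
\[
\alpha=2q+4=(2+o(1))\,d^{1/3}.
\]
\end{theorem}

This improves on Kahale's bound already at $d=343$. At the price of a constant factor in $\alpha$, the graphs can also be made lossless on both sides, with any imbalance.

\begin{theorem}
\label{thm:lossless}
Let $0<\epsilon<1$, and let $\Delta\geq D\geq(72/\epsilon^2)^3$ be integers. For some $\mu>0$, there is a strongly explicit infinite family of $(D,\Delta)$-biregular twosided $(\mu,\epsilon)$-lossless expanders that are $(\mu,24D^{1/3}/\epsilon)$-sparse. Each graph carries a free action of a group whose order is linear in the number of vertices.
\end{theorem}

Without the sparsity conclusion, Theorem~\ref{thm:lossless} is essentially the main theorem of \cite{HLMRZ25}. Our proof does not use theirs.

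Our third result concerns compressed sensing. Guruswami, Manohar, and Mosheiff~\cite{GMM22} showed that random sparse matrices are $\ell_p$-restricted isometries at linear sparsity for every $1\leq p<2$, and that this fails at $p=2$. From lossless expanders they obtained explicit matrices for $p$ below a constant $p_0<2$, and the expanders of \cite{Gol24} give $p_0=3/2$. For larger $p<2$, only the weaker $\ell_p$-spread property had been achieved explicitly with sparse matrices~\cite{Kar11}. We obtain the whole range.

\begin{theorem}
\label{thm:rip}
For all $1\leq p<2$ and $\beta,\epsilon>0$, there are constants $D$ and $\mu>0$ with the following property. For every sufficiently large $N$, there is an explicit $0/1$ matrix $M$ with $N$ columns, at most $\beta N$ rows, and $O(1)$ ones in each row and column, such that every $x\in\bR^N$ with at most $\mu N$ nonzero entries satisfies
\[
(1-\epsilon)D^{1/p}\|x\|_p\leq\|Mx\|_p\leq(1+\epsilon)D^{1/p}\|x\|_p.
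\]
\end{theorem}

We do not reach the value $\alpha=2+\epsilon$ of random graphs, which \cite{HLMRZ25} call \emph{ultra-lossless} edge expansion. That problem remains open. Section~\ref{sec:barrier} exhibits an obstruction at $\alpha=\Theta(d^{1/3})$ to arguments that use only local structure and operator norm bounds.

We now outline the construction. The works \cite{Gol24,CRT23,HMMP24,HLMOZ25,HLMRZ25}, following Alon and Capalbo~\cite{AC02}, partition the edges of the graph into constant-sized gadgets. Suppose that each vertex lies in $k$ gadgets of degree $d/k$. A set that fills one gadget has degree $d/k$, while a set that looks sparse in every gadget may still have degree $k$. This reasoning cannot give a bound below $\sqrt d$. We therefore let the gadgets overlap, so that each edge lies in about $d^{2/3}$ of them.

Take $d=q^3$. Our graph $G$ is a lift of the complete bipartite graph $K$ between $[d]$ and $\bF_q^3$. Each affine line $\lambda\subseteq\bF_q^3$ defines a \emph{piece} $[d]\times\lambda$ of $K$, and the part of $G$ lying over this piece splits into components of constant size. We arrange that every small subgraph of $G$ is a forest over each piece, once each left vertex is removed from one piece. Now consider a small subgraph in which all degrees are $Cq$, for a large constant $C$. Any $Cq$ points of $\bF_q^3$ have at least $(C-1)q^2$ collinearities, suitably counted, so each left vertex contributes that many. The forests allow a right vertex to absorb only one collinearity for each of the roughly $q^2$ lines through it. So no such subgraph exists.

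To build the lift, we label the edges of a constant-sized graph by elements of the matrix groups of Kaufman and Oppenheim~\cite{KO18}. The labels are chosen so that every long path over the $i$th piece visits a constant fraction of a coset of a subgroup $H_i$. A small set always has an element that lies in at most one such ``heavy'' coset. This last step is the heavy-vertex argument of Golowich~\cite{Gol24}. High-dimensional expanders were also used as base objects in \cite{Gol24,CRT23,HLMOZ25,HLMRZ25}. The new ingredients are the overlapping pieces, the labeling that handles all of them at once, and the count of collinearities.

\section{Preliminaries}
\label{sec:prelim}

All graphs are simple. We write $L(G)$ and $R(G)$ for the sides of a bipartite graph, $N_G(S)$ for the neighborhood of $S$, and $e(S,T)$ for the number of edges between $S\subseteq L(G)$ and $T\subseteq R(G)$. A $(D,\Delta)$-biregular graph has left-degree $D$ and right-degree $\Delta$. Let $a^+=\max\{a,0\}$. Counting edges shows that a bipartite forest with sides $X$ and $Y$ satisfies
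\begin{equation}
\label{eq:forest}
\sum_{x\in X}(\deg(x)-1)^+\leq|Y|.
\end{equation}

\begin{definition}
A family of bounded-degree graphs is \textbf{strongly explicit} if the neighbors of a given vertex of a member $G$ can be listed in time polynomial in $\log|V(G)|$.
\end{definition}

\begin{definition}
A \textbf{lift} of a graph $K$ is a graph $G$ with a surjective homomorphism $G\to K$ that maps the neighbors of each vertex bijectively to the neighbors of its image. The image of a vertex or edge is its \textbf{type}. A subgraph of $G$ lies \textbf{over} $F\subseteq E(K)$ if all of its edges have types in $F$.
\end{definition}

Paths and cycles in a lift project to nonbacktracking walks, so lifting does not decrease the girth. Every finite graph has finite lifts of arbitrarily large girth, because free groups are residually finite.

We next recall the groups of \cite{KO18}, whose analysis builds on work of Ershov and Jaikin-Zapirain~\cite{EJ10}. Fix $k\geq3$ and a prime $Q\geq4k^2$, and read indices in $[k]$ modulo $k$. For $i\neq j$, let $e_{ij}(f)$ be the identity matrix with $f$ added in position $(i,j)$. Inside $\SL_k(\bF_Q[t])$, define
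\[
U_i=\{e_{i,i+1}(a+bt):a,b\in\bF_Q\},\qquad U_A=\langle U_i:i\in A\rangle\quad(A\subseteq[k]),\qquad H_i=U_{[k]\setminus\{i\}}.
\]
If the indices are ordered as $i+1,\dots,i+k$, then $H_i$ consists of upper unitriangular matrices whose $j$th superdiagonal has entries of degree at most $j$. Hence $H_i$ is finite, and for $s\geq k$ it embeds in
\[
\Gamma_s=\SL_k\bigl(\bF_Q[t]/(t^s)\bigr).
\]
We identify $H_i$ with its image. For distinct $i,j,l$ we have $[e_{ij}(f),e_{jl}(f')]=e_{il}(ff')$. So the $U_i$ generate all elementary matrices, and therefore generate $\Gamma_s$, as $\bF_Q[t]/(t^s)$ is a local ring.

Let $P_A$ be the orthogonal projection on $\bC^{\Gamma_s}$ given by $(P_Af)(g)=\bE_u f(gu)$, where $u$ is uniform in the image of $U_A$. Thus $P_{[k]}$ projects onto the constants. The following lemma is known in substance \cite{KO18,DD19}. We include a proof, whose second step is the squaring argument of \cite{FNW92}.

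\begin{lemma}
\label{lem:groups}
Let $\gamma=24k^2/\sqrt Q$. For all $s\geq k$ and $A,B\subseteq[k]$, we have $\|P_AP_B-P_{A\cup B}\|\leq\gamma$.
\end{lemma}

\begin{proof}
Put $\eta=Q^{-1/2}$, $P_i=P_{\{i\}}$, and $P_{ij}=P_{\{i,j\}}$. We first show that
\begin{equation}
\label{eq:pair}
\|P_iP_j-P_{ij}\|\leq\eta\qquad\text{for }i\neq j.
\end{equation}
Commutators of $U_i$ with $U_j$ are central in $\langle U_i,U_j\rangle$. So on an irreducible subrepresentation of this group, $[u,u']$ acts as a scalar $\psi(u,u')$, which is a character in each of $u\in U_i$ and $u'\in U_j$. If $\psi$ is trivial, then $P_iP_j=P_{ij}$ there. Otherwise $P_{ij}=0$ there, and the elements $u$ with $\psi(u,\cdot)\equiv1$ form a subgroup of index at least $Q$ in $U_i$. Let $v$ be a unit vector fixed by $U_j$. For $u$ outside that subgroup, $U_j$ acts on $uv$ by a nontrivial character, so $uv\perp v$. Thus $\|P_iv\|^2=\bE_u\langle uv,v\rangle\leq1/Q$, which proves \eqref{eq:pair}.

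Next let $X_i=I-P_i$ and $X_A=\sum_{i\in A}X_i$. Any two orthogonal projections satisfy $\|P+P'\|\leq1+\|PP'\|$. Applying this to $P_i-P_{ij}$ and $P_j-P_{ij}$ shows that the nonzero eigenvalues of $X_i+X_j$ are at least $1-\eta$. Hence
\[
X_iX_j+X_jX_i=(X_i+X_j)^2-(X_i+X_j)\succeq-\eta(X_i+X_j).
\]
Summing over pairs gives $X_A^2\succeq(1-k\eta)X_A\succeq X_A/2$. The kernel of $X_A$ is the image of $P_A$, so $\|(I-P_A)v\|\leq2\|X_Av\|$ for all $v$.

Finally, let $W$ be a product of at most $2k$ factors $P_i$ with $i\in A$, in which every $i\in A$ occurs. By \eqref{eq:pair}, exchanging two adjacent factors changes $W$ by at most $2\eta$ in norm. Moving $P_i$ to the front shows that $\|X_iW\|\leq4k\eta$. As $P_AW=P_A$, we get $\|W-P_A\|\leq2\|X_AW\|\leq8k^2\eta$. The lemma follows by applying this bound to $\prod_{i\in A}P_i$, to $\prod_{i\in B}P_i$, and to the product of the two.
\end{proof}

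\section{Construction}
\label{sec:construct}

The input to our construction is a constant-sized object that we call a template. We first describe the construction for an arbitrary template, and then choose the template used for our theorems.

\subsection{General framework}

\begin{definition}
A \textbf{template} is a finite bipartite graph $K$ together with $k\geq3$ edge sets $F_1,\dots,F_k\subseteq E(K)$, called \textbf{pieces}, such that the pieces cover $E(K)$ and $F_i\cap F_j$ contains no cycle whenever $i\neq j$. Empty pieces are allowed.
\end{definition}

Fix a template, and take the groups of Section~\ref{sec:prelim} with the same $k$. For $e\in E(K)$, let
\[
A(e)=\{i\in[k]:e\notin F_i\}.
\]
If $e\in F_i$, then $U_{A(e)}\subseteq H_i$. In particular, every $U_{A(e)}$ is finite.

Let $K'$ be a finite lift of $K$. A \textbf{labeling} of $K'$ assigns to each directed edge $(u,v)$ of type $e$ an element $h(u,v)\in U_{A(e)}$, subject to $h(v,u)=h(u,v)^{-1}$. Given a labeling and $s\geq k$, we define a graph $G_s$ as follows.
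\begin{itemize}
\item The vertex set is $V(K')\times\Gamma_s$.
\item For each edge $(u,v)$ of $K'$ and each $g\in\Gamma_s$, the vertex $(u,g)$ is adjacent to $(v,g\,h(u,v))$.
\end{itemize}

\begin{claim}
\label{claim:basic}
Each $G_s$ is a lift of $K'$, and hence of $K$. The group $\Gamma_s$ acts freely on its vertices and edges. For fixed $K'$ and $h$, the family $(G_s)_{s\geq k}$ is strongly explicit.
\end{claim}

\begin{proof}
The covering map is $(u,g)\mapsto u$, and $\Gamma_s$ acts by left multiplication on the second coordinate. Finding a neighbor takes one multiplication of $k\times k$ matrices over $\bF_Q[t]/(t^s)$. The elements of $\Gamma_s$ are also easy to index. Given the reduction of a matrix modulo $t$, select the first entry whose cofactor is a unit. The other entries can be extended freely, and the determinant then fixes the selected one. In particular, $|\Gamma_s|=|\SL_k(\bF_Q)|\,Q^{(k^2-1)(s-1)}$.
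\end{proof}

\subsection{Choosing the parameters}
\label{sec:param}

We make the following choices, none of which depends on $s$.
\begin{itemize}
\item Let $w\geq\max\{2,|V(K)|\}$ be an even integer, and let $\delta=w^{-w}/4$.
\item Let $Q$ be a prime large enough that $\gamma=24k^2/\sqrt Q\leq\delta^2/k^2$. Then $Q\geq4k^2$ and $w\gamma\leq\delta$.
\item Let $\ell$, $K'$, and $h$ be given by the next lemma. They can be found by exhaustive search.
\end{itemize}

\begin{lemma}
\label{lem:label}
There are a positive multiple $\ell$ of $w$, a finite lift $K'$ of $K$ of girth greater than $\ell$, and a labeling $h$ of $K'$ with the following property. For every $i\in[k]$ and every path $v_0,\dots,v_\ell$ in $K'$ over $F_i$, the partial products $g_j=h(v_0,v_1)\cdots h(v_{j-1},v_j)\in H_i$ satisfy
\begin{equation}
\label{eq:cover}
|\{g_0,g_w,g_{2w},\dots,g_\ell\}|\geq\delta|H_i|.
\end{equation}
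\end{lemma}

\begin{proof}
Let $\ell=wz$ for a large integer $z$, and let $K'$ be any finite lift of girth greater than $\ell$. Choose the labels of the edges of $K'$ independently and uniformly from their respective groups.

Fix a path of length $\ell$ over $F_i$. Then $g_0=1,g_1,\dots,g_\ell$ is a Markov chain on $H_i$. A step along an edge of type $e$ has as its transition matrix the restriction of $P_{A(e)}$ to the invariant subspace $\bC^{H_i}$.

The types $e_1,\dots,e_w$ of any $w$ consecutive edges form a nonbacktracking walk in $F_i$. This walk contains a cycle, because $w\geq|V(K)|$. So for each $j\neq i$ it has an edge outside $F_j$, which means that $A(e_1)\cup\dots\cup A(e_w)=[k]\setminus\{i\}$. Let $J$ be the projection onto the constants in $\bC^{H_i}$. By repeated use of Lemma~\ref{lem:groups}, the transition matrix $M_a$ from $g_{(a-1)w}$ to $g_{aw}$ satisfies $\|M_a-J\|\leq w\gamma\leq\delta$.

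Let $Z\subseteq H_i$ have size at most $\delta|H_i|$, and let $I_Z$ be the coordinate projection onto $Z$. Then $\|I_ZM_aI_Z\|\leq2\delta$, so
\[
\Pr[g_0,g_w,\dots,g_\ell\in Z]=\Bigl\langle\one_{\{1\}},\prod_{a=1}^z(I_ZM_aI_Z)\,\one_{H_i}\Bigr\rangle\leq\sqrt{|H_i|}\,(2\delta)^z=\sqrt{|H_i|}\,2^{-z}w^{-\ell}.
\]
By a union bound over $Z$, the path violates \eqref{eq:cover} with probability at most $C2^{-z}w^{-\ell}$, where $C=\max_i2^{|H_i|}\sqrt{|H_i|}$ does not depend on $z$.

A path of length $\ell$ lies over at most one piece, and its bad event depends only on its own labels. All degrees are at most $w$, so it shares an edge with at most $2\ell^2w^\ell$ directed paths of length $\ell$, including itself. For large $z$ we have $C2^{-z}w^{-\ell}\cdot2\ell^2w^\ell=2Cw^2z^22^{-z}\leq1/4$. The Lov\'asz Local Lemma then gives a labeling that avoids all the bad events.
\end{proof}

\subsection{Choosing the template}
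\label{sec:template}

The \textbf{affine template} has as parameters a prime $q$, a dimension $n\geq2$, degrees $D\leq q^n$ and $\Delta$, and an integer $m\leq q$ that is either $1$ or prime. Only Theorem~\ref{thm:lossless} needs $m>1$. A \emph{direction} is a one-dimensional subspace of $\bF_q^n$, and there are $r=(q^n-1)/(q-1)\geq m+1$ of them. Call $m+1$ of the directions \emph{special}. For each direction $\theta$, choose a partition $\Pi_\theta$ of $[\Delta]$ into at most $m$ parts, such that
\begin{enumerate}[label=(\roman*)]
\item every part has size at most $\Delta/m+m$, and
\item any two elements of $[\Delta]$ lie in a common part of $\Pi_\theta$ for some special $\theta$.
\end{enumerate}
For $m=1$, take the trivial partition. For prime $m$, map $[\Delta]$ to $\bF_m^2$ with fibers of size at most $\lceil\Delta/m^2\rceil$, and pull back the $m+1$ parallel classes of lines. Assign these partitions bijectively to the special directions, and use any of them for the other directions.

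Let $K$ be the complete bipartite graph with $L(K)=[\Delta]$ and with $R(K)$ any set of $D$ points of $\bF_q^n$. For each affine line $\lambda\subseteq\bF_q^n$, with direction $\theta$, and each part $B\in\Pi_\theta$, we include the piece
\[
F_{B,\lambda}=B\times(\lambda\cap R(K)).
\]
The pieces cover $E(K)$. Two pieces with the same line are disjoint, and two pieces with different lines share at most a star. So this is a template, and its lifts are $(D,\Delta)$-biregular.

\section{Proof of edge expansion}
\label{sec:proof}

Let $G=G_s$. For a set $S$ contained in one side of $G$, let $E_i(S)$ be the set of edges of $G$ that lie over $F_i$ and have an endpoint in $S$. The following proposition holds for every template, and all three theorems are derived from it.

\begin{proposition}
\label{prop:forest}
Let $\mu=\delta^2/(k^2|V(K')|)$. If $S$ is contained in either side of $G$ and $|S|\leq\mu|V(G)|$, then there is a map $\chi:S\to[k]$ such that $E_i(\{x\in S:\chi(x)\neq i\})$ is a forest for every $i\in[k]$.
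\end{proposition}

\begin{proof}
We remove the vertices of $S$ one at a time, using the following claim.

\begin{claim}
\label{claim:peel}
Every nonempty $S'\subseteq S$ has a vertex that lies on a cycle of $E_i(S')$ for at most one $i$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:peel}]
Let $Z\subseteq\Gamma_s$ be the set of second coordinates of the vertices of $S'$. Then $0<|Z|\leq(\delta^2/k^2)|\Gamma_s|$. Define $f_i=P_{[k]\setminus\{i\}}\one_Z$, so that $f_i(g)=|Z\cap gH_i|/|H_i|$.

Suppose that $(v_0,g)\in S'$ lies on a cycle of $E_i(S')$. The girth of $K'$ exceeds $\ell$. So the cycle has length greater than $\ell$, and its first $\ell$ steps project to a path $v_0,\dots,v_\ell$ in $K'$ over $F_i$. In the notation of Lemma~\ref{lem:label}, the $j$th vertex of the cycle is $(v_j,gg_j)$. For even $j$, this vertex is on the side containing $S'$. It therefore belongs to $S'$, since each edge of the cycle has an endpoint in $S'$. As $w$ is even, \eqref{eq:cover} gives $f_i(g)\geq\delta$.

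If the claim fails, then every $g\in Z$ has $f_i(g)\geq\delta$ for at least two indices $i$. The $f_i$ are nonnegative, so
\[
\sum_{i<j}\langle f_i,f_j\rangle\geq\delta^2|Z|.
\]
But for $i\neq j$, the sets $[k]\setminus\{i\}$ and $[k]\setminus\{j\}$ have union $[k]$, so Lemma~\ref{lem:groups} gives
\[
\langle f_i,f_j\rangle\leq\Bigl(\frac{|Z|}{|\Gamma_s|}+\gamma\Bigr)|Z|\leq\frac{2\delta^2}{k^2}|Z|.
\]
There are fewer than $k^2/2$ pairs, which is a contradiction.
\end{proof}

Start with $S'=S$. Take a vertex $x$ given by Claim~\ref{claim:peel}, and let $\chi(x)$ be the index $i$ for which $x$ lies on a cycle of $E_i(S')$, or any index if there is none. Delete $x$ from $S'$, and repeat until $S'$ is empty.

Suppose that $E_i(\{x\in S:\chi(x)\neq i\})$ contains a cycle, and let $x$ be the first of its vertices to be deleted. Just before this deletion, the whole cycle was in $E_i(S')$. Hence $\chi(x)=i$, a contradiction.
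\end{proof}

To apply the proposition to the affine template, we count the collinearities of a set $Y\subseteq\bF_q^n$ by
\[
\Phi(Y)=\sum_{\lambda}(|Y\cap\lambda|-1)^+,
\]
where the sum is over all affine lines.

\begin{lemma}
\label{lem:lines}
For all $Y\subseteq\bF_q^n$ and $0\leq j\leq n-1$, we have $\Phi(Y)\geq q^j(|Y|-q^j)$.
\end{lemma}

\begin{proof}
Let $W$ be a subspace of codimension $j$. If a coset of $W$ contains $a\geq1$ points of $Y$, then the lines in that coset through one of these points partition the other $a-1$. Summing over the $q^j$ cosets, the lines with direction in $W$ contribute at least $|Y|-q^j$ to $\Phi(Y)$. A uniformly random $W$ contains a given direction with probability $(q^{n-j}-1)/(q^n-1)\leq q^{-j}$. Taking expectations gives $q^{-j}\Phi(Y)\geq|Y|-q^j$.
\end{proof}

\begin{proposition}
\label{prop:bounds}
Let $G=G_s$ be built from the affine template. Call a set \emph{small} if it has at most $\mu|V(G)|$ vertices, with $\mu$ as in Proposition~\ref{prop:forest}. Let $S\subseteq L(G)$ and $T\subseteq R(G)$.
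\begin{enumerate}[label=(\alph*)]
\item If $S$ is small, then $e(S,T)\leq(q^j+1)|S|+mrq^{-j}|T|$ for all $1\leq j\leq n-1$.
\item If $S$ is small, then $|N_G(S)|\geq(D-q-(m+1)q^{n-1})|S|$.
\item If $T$ is small, then $|N_G(T)|\geq(\Delta-\Delta/m-m-mr)|T|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S_B$ be the set of vertices of $S$ with type in $B$, and let $T_\lambda$ be the set of vertices of $T$ with type in $\lambda$. Each point lies on $r$ lines, and each line gives at most $m$ pieces. So the sum of $|T_\lambda|$ over all pieces $(B,\lambda)$ is at most $mr|T|$. Recall also that the neighbors of any vertex have distinct types.

\medskip\noindent(a) Apply Proposition~\ref{prop:forest} to $S$. For $x\in S$, let $Y_x\subseteq\bF_q^n$ be the set of types of its neighbors in $T$, so that $\sum_x|Y_x|=e(S,T)$. For each piece $(B,\lambda)$, inequality \eqref{eq:forest} gives
\[
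\sum_{x\in S_B:\ \chi(x)\neq(B,\lambda)}(|Y_x\cap\lambda|-1)^+\leq|T_\lambda|.
\]
Now sum over all pieces. For each $x$, every line occurs exactly once on the left, except that the line of $\chi(x)$ may be missing. The missing term is less than $q$. By Lemma~\ref{lem:lines},
\[
q^j\bigl(e(S,T)-q^j|S|\bigr)\leq\sum_{x\in S}\Phi(Y_x)\leq q|S|+mr|T|.
\]
Dividing by $q^j$ proves (a).

\medskip\noindent(b) Start with all edges incident to $S$, and at each $x\in S$ discard the at most $q$ edges over the piece $\chi(x)$. At least $(D-q)|S|$ edges remain, and they form a forest over every piece. For $y\in R(G)$, let $C_y\subseteq[\Delta]$ be the set of types of its neighbors along the remaining edges. Applying property (ii) to one element of $C_y$ paired with each of the others, we get
\[
(|C_y|-1)^+\leq\sum_{\theta\text{ special}}\ \sum_{B\in\Pi_\theta}(|C_y\cap B|-1)^+.
\]
Fix a special $\theta$ and one of the $q^{n-1}$ lines $\lambda$ in direction $\theta$. For $B\in\Pi_\theta$, the sum of $(|C_y\cap B|-1)^+$ over all $y$ with type in $\lambda$ is at most $|S_B|$, by \eqref{eq:forest}. Summing over $B$, $\lambda$, and $\theta$ gives $\sum_y(|C_y|-1)^+\leq(m+1)q^{n-1}|S|$. Part (b) follows, since $|N_G(S)|\geq\sum_y|C_y|-\sum_y(|C_y|-1)^+$.

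\medskip\noindent(c) Apply Proposition~\ref{prop:forest} to $T$. Start with all edges incident to $T$, and at each $y\in T$ discard the edges over $\chi(y)$. By property (i), at least $(\Delta-\Delta/m-m)|T|$ edges remain. They form a forest over every piece. For $x\in L(G)$, let $Y_x$ be the set of types of its neighbors along the remaining edges. Using Lemma~\ref{lem:lines} with $j=0$, and then summing \eqref{eq:forest} over all pieces, we get
\[
\sum_x(|Y_x|-1)^+\leq\sum_x\Phi(Y_x)\leq mr|T|.
\]
We conclude as in (b).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lossless}]
Take $n=3$, and let $q$ be the least prime with $q^3\geq D$. Explicitness and the group action come from Claim~\ref{claim:basic}. We have $r=q^2+q+1\leq q(q+2)$. So part (a) of Proposition~\ref{prop:bounds}, with $j=1$, shows that a small set $S\cup T$ spans at most $m(q+2)(|S|+|T|)$ edges. That is, $G_s$ is $(\mu,2m(q+2))$-sparse. Setting $D=\Delta=d$ and $m=1$ proves Theorem~\ref{thm:main}, where $q=(1+o(1))d^{1/3}$ by the prime number theorem.

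For Theorem~\ref{thm:lossless}, let $m$ be a prime in $[2/\epsilon,4/\epsilon]$. Then $m\leq D^{1/3}\leq q\leq2D^{1/3}$ and $r\leq8D^{2/3}$, and $2m(q+2)\leq24D^{1/3}/\epsilon$. Since $D^{1/3}\geq72/\epsilon^2$ and $\Delta\geq D$, the losses in parts (b) and (c) satisfy
\[
q+(m+1)q^2\leq\frac{32D^{2/3}}{\epsilon}\leq\epsilon D
\qquad\text{and}\qquad
\frac\Delta m+m+mr\leq\frac{\epsilon\Delta}2+\frac{36D^{2/3}}\epsilon\leq\epsilon\Delta.\qedhere
\]
\end{proof}

\begin{remark}
The analysis of the graphs in Theorem~\ref{thm:main} is asymptotically exact. When $d=q^3$, a connected component over one piece is a $(q,d)$-biregular graph of constant size, and its average degree is $(2-o(1))q$.
\end{remark}

\begin{remark}
The cutoff $\mu$ is independent of the number of vertices, but it is extremely small as a function of the degree. In contrast, the onesided constructions of \cite{CRVW02,Gol24} have inverse polynomial cutoffs. We have not tried to optimize $\mu$.
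\end{remark}

\section{Proof of restricted isometry}
\label{sec:rip}

The argument of \cite{GMM22} uses only vertex expansion. We use in addition the whole family of bounds in Proposition~\ref{prop:bounds}(a), in high dimension.

\begin{proof}[Proof of Theorem~\ref{thm:rip}]
Let $n=\lceil2/(2-p)\rceil$ and $c=\lceil2/\beta\rceil$, and let $q$ be a large prime. Build $G=G_s$ from the affine template with $m=1$, $D=q^n$, and $\Delta=cD$. Let $M$ be its biadjacency matrix, with columns indexed by $L(G)$. It has $|L(G)|/c$ rows. Fix a vector $x$ whose support $S$ is small. We will partition the edges incident to $S$.

By Proposition~\ref{prop:bounds}(b), every $S'\subseteq S$ has at least $(D-3q^{n-1})|S'|$ neighbors. By Hall's theorem, there is a set $E^*$ consisting of exactly $D-3q^{n-1}$ edges at each vertex of $S$, whose right endpoints are all distinct. The other edges incident to $S$ form a graph with left-degrees at most $4q^{n-1}$.

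For $1\leq j\leq n-1$, Proposition~\ref{prop:bounds}(a) gives $e(S',T)\leq2q^j|S'|+2q^{n-1-j}|T|$ for all $S'\subseteq S$ and all $T$. So any nonempty set of edges incident to $S$ has a left endpoint of degree at most $4q^j$, or a right endpoint of degree at most $4q^{n-1-j}$. By repeatedly removing the edges at such an endpoint, we can split the set into a part with left-degrees at most $4q^j$ and a part with right-degrees at most $4q^{n-1-j}$.

Apply this splitting to the edges outside $E^*$ for $j=n-2,\dots,1$ in turn. At each step, call the second part $E^{(j)}$ and continue with the first part. Call the final remainder $E^{(0)}$. Then
\begin{itemize}
\item for $1\leq j\leq n-2$, the set $E^{(j)}$ has left-degrees at most $4q^{j+1}$ and right-degrees at most $4q^{n-1-j}$;
\item the set $E^{(0)}$ has left-degrees at most $4q$ and right-degrees at most $cD$.
\end{itemize}
Let $M^*$ and $M^{(j)}$ be the corresponding matrices, so that $Mx=M^*x+\sum_jM^{(j)}x$. We have $\|M^*x\|_p^p=(1-3/q)D\|x\|_p^p$. By H\"older's inequality, a $0/1$ matrix $M'$ with at most $a$ ones per column and $b$ ones per row satisfies $\|M'x\|_p^p\leq ab^{p-1}\|x\|_p^p$. Therefore
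\begin{align*}
\|M^{(j)}x\|_p^p&\leq16D\,q^{-(n-1-j)(2-p)}\|x\|_p^p\leq16D\,q^{p-2}\|x\|_p^p\qquad(1\leq j\leq n-2),\\
\|M^{(0)}x\|_p^p&\leq4cD\,q^{1-n(2-p)}\|x\|_p^p\leq(4c/q)D\|x\|_p^p.
\end{align*}
By the triangle inequality,
\[
\Bigl|\|Mx\|_p-D^{1/p}\|x\|_p\Bigr|\leq\Bigl(3/q+n(16q^{p-2})^{1/p}+(4c/q)^{1/p}\Bigr)D^{1/p}\|x\|_p.
\]
The factor in parentheses is at most $\epsilon$ once $q$ is large enough.

To obtain exactly $N$ columns, take the largest $s$ with $|L(G_s)|\leq N$. Form a block diagonal matrix from $\lceil N/|L(G_s)|\rceil$ copies of $M$, and delete the surplus columns. The result has at most $2N/c\leq\beta N$ rows. The ratio $|\Gamma_{s+1}|/|\Gamma_s|$ is constant, so the number of blocks is bounded and the sparsity remains linear in $N$.
\end{proof}

\section{A barrier at the exponent $1/3$}
\label{sec:barrier}

The graphs $G_s$ are quotients of a single infinite graph $\cX$ on $V(K')\times\Lambda$, where $\Lambda=\SL_k(\bF_Q[t])$. If we translate a subset of $G_s$ by a random group element and pull it back, we get a $\Lambda$-invariant random subset of $\cX$. The only global information that our proof uses is Lemma~\ref{lem:groups}, which bounds the norms of certain elements of the group algebra on mean-zero functions.

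Call an invariant random set $\mathbf S$ \textbf{tempered} if the representation of $\Lambda$ on the mean-zero square-integrable functions of $\mathbf S$ embeds in a multiple of $\ell^2(\Lambda)$. Such a set obeys every operator norm bound that holds in the regular representation, including all bounds of Ramanujan type. The next proposition shows that, whatever the local structure of the graph, such bounds cannot exclude sets of arbitrarily small density with induced degree $\Omega(d^{1/3})$. It limits this method of proof, and does not rule out better explicit graphs. The proof uses a Poisson process of tree-indexed random walks, in the spirit of \cite{BP94,Zhu18}.

\begin{proposition}
\label{prop:barrier}
Let a countable group $\Lambda$ act on a countable $d$-regular graph $\cX$, freely on the vertices, where $d\geq64$. Let $b=\lfloor d^{1/3}/2\rfloor$. For every $\mu>0$, there is a tempered invariant random set $\mathbf S\subseteq V(\cX)$, not almost surely empty, such that $\Pr[v\in\mathbf S]\leq\mu$ for all $v$, and every vertex of $\mathbf S$ has at least $b$ neighbors in $\mathbf S$.
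\end{proposition}

\begin{proof}
It suffices to find a nonzero $\sigma$-finite measure-preserving $\Lambda$-space $(\Omega,\nu)$, and an equivariant map $\omega\mapsto Z(\omega)$ to nonempty vertex sets inducing minimum degree at least $b$, such that $\sup_v\nu\{\omega:v\in Z(\omega)\}<\infty$ and $L^2(\Omega)$ embeds in a multiple of $\ell^2(\Lambda)$. Indeed, let $\mathbf S$ be the union of the sets $Z(\omega)$ over a Poisson process whose intensity is a small multiple of $\nu$. The mean-zero functions of this process form the sum of the positive symmetric powers of $L^2(\Omega)$ \cite[Chapter~18]{LP17}. Tensor powers of $\ell^2(\Lambda)$ are multiples of $\ell^2(\Lambda)$, so $\mathbf S$ is tempered.

If some finite nonempty set $Z$ induces minimum degree at least $b$, take $\Omega=\Lambda$ with counting measure and $Z(g)=gZ$.

Otherwise, every finite subgraph has an orientation with out-degrees less than $b$. Its adjacency matrix is then $B+B^\top$ with $\|B\|\leq\sqrt{bd}$. So the adjacency operator $A$ of $\cX$ has norm at most $2\sqrt{bd}<(d-1)/b$, and the operator $C=\sum_{j\geq0}(bA/(d-1))^j$ is bounded.

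Let $W$ be the free product of $b$ groups of order two, viewed as a $b$-regular tree. Let $\widetilde\Omega$ be the space of locally injective graph homomorphisms $\omega:W\to\cX$. Define a measure $\widetilde\nu$ by choosing $\omega(1)$ according to counting measure, and extending outward uniformly at random subject to local injectivity. A given restriction to a finite subtree $\tau$ containing $1$ has measure $d^{|E(\tau)|}\prod_{x\in V(\tau)}(d-\deg_\tau x)!/d!$. This expression does not refer to the root, so $\widetilde\nu$ is invariant under the commuting actions of $W$ and $\Lambda$. Along a geodesic, $\omega$ is a nonbacktracking random walk, and hence
\begin{equation}
\label{eq:green}
\sum_{x\in W}\widetilde\nu\{\omega:\omega(1)=u,\ \omega(x)=v\}\leq C(u,v).
\end{equation}

In particular, almost every $\omega$ is finite-to-one. The stabilizer of such an $\omega$ in $W$ is finite. It is then trivial, because a nontrivial element of finite order flips an edge, whose endpoints have distinct images. Fix an enumeration of $V(\cX)$. In each $W$-orbit, only finitely many maps send $1$ to the first vertex of their common image, and selecting one of these by a Borel ordering gives a fundamental domain. Let $(\Omega,\nu)$ be the quotient by $W$, and let $Z(\omega)$ be the image of $\omega$. This set induces minimum degree at least $b$, and $\nu\{v\in Z(\omega)\}\leq\widetilde\nu\{\omega(1)=v\}=1$.

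Finally, let $f$ be a function on $\widetilde\Omega$ with $|f|\leq1$ that is supported on $\{\omega(1)=u\}$, and let $\bar f$ be its sum over $W$-orbits. By \eqref{eq:green}, $\bar f\in L^2(\Omega)$ and $|\langle\bar f,g\bar f\rangle|\leq C(u,gu)$. The right side is square-summable over $g\in\Lambda$, since $C$ is bounded and the action is free. A theorem of Godement states that a square-summable positive definite function is a diagonal matrix coefficient of the regular representation \cite[Theorem~13.8.6]{Dix77}. So the subrepresentation generated by $\bar f$ embeds in $\ell^2(\Lambda)$. The functions $\bar f$ span a dense subspace, and hence $L^2(\Omega)$ embeds in a multiple of $\ell^2(\Lambda)$.
\end{proof}

\begin{thebibliography}{HLMOZ25}
\small

\bibitem[AC02]{AC02} N.~Alon and M.~Capalbo. Explicit unique-neighbor expanders. \emph{FOCS}, 2002.

\bibitem[AIRT26]{AIRT26} Y.~Aharon-Holzman, M.~Ilan, A.~Reiner, and A.~Ta-Shma. Full-rank constructions of explicit lossless expanders and good small-set qLTCs. arXiv:2611.02963, 2026.

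\bibitem[BP94]{BP94} I.~Benjamini and Y.~Peres. Markov chains indexed by trees. \emph{Annals of Probability} 22, 1994.

\bibitem[CRT23]{CRT23} I.~Cohen, R.~Roth, and A.~Ta-Shma. HDX condensers. \emph{FOCS}, 2023.

\bibitem[CRVW02]{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. \emph{STOC}, 2002.

\bibitem[DD19]{DD19} Y.~Dikstein and I.~Dinur. Agreement testing theorems on layered set systems. \emph{FOCS}, 2019.

\bibitem[Dix77]{Dix77} J.~Dixmier. \emph{$C^*$-Algebras}. North-Holland, 1977.

\bibitem[EJ10]{EJ10} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Inventiones Mathematicae} 179, 2010.

\bibitem[FNW92]{FNW92} M.~Fannes, B.~Nachtergaele, and R.~F.~Werner. Finitely correlated states on quantum spin chains. \emph{Communications in Mathematical Physics} 144, 1992.

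\bibitem[GMM22]{GMM22} V.~Guruswami, P.~Manohar, and J.~Mosheiff. $\ell_p$-spread and restricted isometry properties of sparse random matrices. \emph{CCC}, 2022. arXiv:2108.13578.

\bibitem[Gol24]{Gol24} L.~Golowich. New explicit constant-degree lossless expanders. \emph{SODA}, 2024.

\bibitem[HLMOZ25]{HLMOZ25} J.-T.~Hsieh, T.-C.~Lin, S.~Mohanty, R.~O'Donnell, and R.~Y.~Zhang. Explicit two-sided vertex expanders beyond the spectral barrier. \emph{STOC}, 2025.

\bibitem[HLMRZ25]{HLMRZ25} J.-T.~Hsieh, A.~Lubotzky, S.~Mohanty, A.~Reiner, and R.~Y.~Zhang. Explicit lossless vertex expanders. \emph{FOCS}, 2025. arXiv:2504.15087.

\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bulletin of the AMS} 43, 2006.

\bibitem[HMMP24]{HMMP24} J.-T.~Hsieh, T.~McKenzie, S.~Mohanty, and P.~Paredes. Explicit two-sided unique-neighbor expanders. \emph{STOC}, 2024.

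\bibitem[Kah95]{Kah95} N.~Kahale. Eigenvalues and expansion of regular graphs. \emph{Journal of the ACM} 42, 1995.

\bibitem[Kar11]{Kar11} Z.~Karnin. Deterministic construction of a high dimensional $\ell_p$ section in $\ell_1^n$ for any $p<2$. \emph{STOC}, 2011.

\bibitem[KK22]{KK22} A.~Kamber and T.~Kaufman. Combinatorics via closed orbits: number theoretic Ramanujan graphs are not unique neighbor expanders. \emph{STOC}, 2022. arXiv:2103.04311.

\bibitem[KO18]{KO18} T.~Kaufman and I.~Oppenheim. Construction of new local spectral high dimensional expanders. \emph{STOC}, 2018.

\bibitem[KY24]{KY24} D.~Kunisky and X.~Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012, 2024.

\bibitem[LP17]{LP17} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[Zhu18]{Zhu18} Q.~Zhu. Branching interlacements and tree-indexed random walks in tori. Preprint, 2018.

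\end{thebibliography}

\end{document}
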